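\documentclass[3p,times]{elsarticle}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[breaklinks,colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}
\begin{frontmatter}

\title{Solutions with prescribed large mass limits for the mean field equation on a compact Riemann surface with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(\Sigma,g)$ be a compact Riemann surface with smooth boundary and let $h$ be a positive smooth function. We determine all limits of $u/\log(1/\lambda)$, as $\lambda\to0$, for solutions of
$$\Delta_gu=\lambda he^u\quad{\rm in}\ \Sigma,\qquad u=0\quad{\rm on}\ \p\Sigma,$$
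with no bound on the mass. They are exactly the superharmonic functions $U\le1$ that vanish on $\p\Sigma$, are harmonic near it, and for which $(\p U)^2$ is a holomorphic quadratic differential. Our main result is that every such $U$ is attained, along the whole family $\lambda\to0$ and without any nondegeneracy assumption. This also determines all limits of $u/\rho$ for the mean field equation as $\rho\to\infty$.

As consequences, the maximal mass is asymptotic to $\kappa\log(1/\lambda)$, where $\kappa$ is the capacity of the Strebel spine of $\Sigma$, and there are planar domains with $p\ge3$ boundary components on which the problem has at least $c(\log(1/\lambda))^{2p-3}$ solutions.
\end{abstract}
\end{frontmatter}

\section{Introduction}

The mean field equation connects the statistical mechanics of point vortices \cite{CLMP} with conformal geometry and self-dual gauge theories. Let $(\Sigma,g)$ be a compact connected Riemann surface with non-empty smooth boundary, $\Delta_g$ be the nonnegative Laplace-Beltrami operator, and $h:\overline\Sigma\to\R$ be positive and smooth. The Dirichlet problem is
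\begin{equation}\label{MF}
\Delta_gu=\rho\frac{he^u}{\int_\Sigma he^udv_g}\quad{\rm in}\ \Sigma,\qquad u=0\quad{\rm on}\ \p\Sigma.
\end{equation}
On planar domains with a hole, Ding-Jost-Li-Wang \cite{DJLW} solved it for $\rho\in(8\pi,16\pi)$, and Chen-Lin \cite{CL} for all positive $\rho\notin8\pi\mathbb N$. Li-Sun-Yang \cite{LSY} extended this to every surface other than the disc, using the min-max scheme of Djadli \cite{Dj}. Thus there are solutions with arbitrarily large $\rho$. These theorems do not tell what such solutions look like, or which shapes can occur.

With $\lambda=\rho/\int_\Sigma he^udv_g$, problem \eqref{MF} becomes
\begin{equation}\label{GE}
\Delta_gu=\lambda he^u\quad{\rm in}\ \Sigma,\qquad u=0\quad{\rm on}\ \p\Sigma,
\end{equation}
and $\rho=\lambda\int_\Sigma he^udv_g$ is called the \emph{mass} of $u$. We always write $L=\log(1/\lambda)$. For planar domains and $h=1$, Nagasaki-Suzuki \cite{NS} proved that as $\lambda\to0$ the solutions tend to zero, or blow up at finitely many points, or have diverging mass. In the second case the limits are governed by the critical points of a vortex energy, and a converse was established by Baraket-Pacard \cite{BP}, del Pino-Kowalczyk-Musso \cite{DKM} and Esposito-Grossi-Pistoia \cite{EGP}.

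Much less is known in the third case. Battaglia \cite{Ba} excluded it on simply connected domains, and Gladiali-Grossi \cite{GG} analyzed radial solutions on annuli. On doubly connected domains, Kowalczyk-Pistoia-Vaira \cite{KPV} constructed solutions of mass comparable to $L$ that concentrate on a curve, for $\lambda$ outside a set of resonances; see also Sourdis \cite{So}. The curve solves a free boundary problem, which Kowalczyk-Pistoia-Rybka-Vaira \cite{KPRV} studied in higher connectivity. The existence of corresponding solutions was left open in \cite{KPV}.

\vspace{2ex}

In this paper we find all the limits in the third case. We call $U\in W_0^{1,2}(\Sigma)$ a \emph{critical potential} if $\mu_U=\Delta_gU$ is a nonnegative measure with compact support in the interior $\Sigma$, and
$$Q_U=4(\p_zU)^2dz^2$$
is a holomorphic quadratic differential. We put $m(U)=\mu_U(\Sigma)$ and $D(U)=\int_\Sigma|\nabla_gU|^2dv_g$. These notions depend only on the conformal structure. We shall see that $U$ is Lipschitz, and that $\mu_U$ is carried by finitely many arcs lying in level sets of $U$. These arcs may close up, branch, or have free ends.

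\begin{theorem}\label{thm1}
Let $1\le q<2$.\\
$(i)$ Let $u_n$ solve \eqref{GE} with $\lambda_n\to0$ and mass $\rho_n$. Up to a subsequence, $u_n/L_n\to U$ in $W_0^{1,q}(\Sigma)$ and $\rho_n/L_n\to m(U)$, where $U$ is a critical potential with $\max U\le1$.\\
$(ii)$ Conversely, let $U$ be any critical potential with $\max U\le1$. For every small $\lambda>0$, problem \eqref{GE} has a solution $u_\lambda$, of mass $\rho_\lambda$, such that $u_\lambda/L\to U$ in $W_0^{1,q}(\Sigma)$ and $\rho_\lambda/L\to m(U)$ as $\lambda\to0$.\\
$(iii)$ A function is a $W_0^{1,q}$ limit of $u_n/\rho_n$, for solutions $u_n$ of \eqref{MF} with $\rho_n\to\infty$, if and only if it is a critical potential with $m(U)=1$.
\end{theorem}

Part $(ii)$ is the main result. The free boundary problem of \cite{KPV,KPRV} asks for a function that equals $1$ on a system of curves, equals $0$ on $\p\Sigma$, is harmonic elsewhere, and has opposite normal derivatives on the two sides of the curves. Such a function is a critical potential. Hence all of them are realized, in any topology and with no excluded values of $\lambda$.

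Next we identify the largest mass. If $\Sigma$ is not a disc, it is obtained conformally by gluing flat cylinders of height one along their upper ends, the lower ends being the components of $\p\Sigma$. This is clear for an annulus. In the other cases it is the theorem of Jenkins and Strebel on differentials with prescribed heights \cite[Theorem 21.1]{St}, applied to the boundary curves in the double of $\Sigma$. The upper ends form a connected graph, the \emph{spine}. The height function $U_*$ is a critical potential, and $\kappa=m(U_*)=D(U_*)$ is the capacity of the spine.

\begin{theorem}\label{thm2}
Assume that $\Sigma$ is not a disc, and let $M(\lambda)$ be the supremum of the masses of all solutions of \eqref{GE}. Then $M(\lambda)/L\to\kappa$ as $\lambda\to0$. If $u_\lambda$ are solutions with $\rho_\lambda/L\to\kappa$, then $u_\lambda/L\to U_*$ in $W_0^{1,q}(\Sigma)$ for $1\le q<2$.
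\end{theorem}

For $\{R_2<|x|<R_1\}$ one finds $\kappa=8\pi/\log(R_1/R_2)$, which is the constant in \cite{KPV}. Our last result counts solutions. Let $\mathfrak n(U)$ be the number of connected components of level sets of $U$ that carry a positive part of $\mu_U$.

\begin{theorem}\label{thm3}
For every critical potential $U\ne0$ there is $c>0$ such that \eqref{GE} has at least $cL^{\mathfrak n(U)}$ solutions for all small $\lambda$. For any $\mathfrak g\ge0$ and $p\ge1$ with $2\mathfrak g+p\ge3$, some surface of genus $\mathfrak g$ with $p$ boundary components admits a critical potential with $\mathfrak n(U)=3\mathfrak g-3+2p$.
\end{theorem}

No genericity is assumed here. For comparison, on a planar domain the degrees computed in \cite{CL}, summed over all intervals $(8k\pi,8(k+1)\pi)$ with $k\le CL$, are of order $L^{p-1}$, while Theorem \ref{thm3} gives $L^{2p-3}$ solutions on suitable domains. We do not prove an upper bound for the number of solutions. We also remark that our solutions are chains of standard bubbles, with masses very close to $8\pi\mathbb N$. Thus Theorem \ref{thm1} $(iii)$ does not decide which limits occur along a sequence $\rho_n$ given in advance.

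\vspace{2ex}

There are two difficulties in the proof of Theorem \ref{thm1} $(ii)$. The number of bubbles diverges, and critical potentials occur in continuous families, so they are not isolated. We fix the number of vortices near each level component of $U$ and run a local min-max argument for the vortex energy. A length-area inequality shows that, with these numbers fixed, $U$ is isolated at its own energy level. A separate estimate prevents single vortices from escaping. Finally we carry out a reduction whose constants grow only polynomially in $L$.

Several tools are borrowed. The symmetrization of the Green kernel goes back to Delort \cite{De} and Senba-Suzuki \cite{SS}. Holomorphic differentials arise from limits of many vortices in the work of Sandier-Serfaty \cite{SaSe} on the Ginzburg-Landau equations, and in that of Mart\'inez-Finkelshtein-Rakhmanov \cite{MR} on Heine-Stieltjes polynomials, whose critical measures suggested our terminology. The length-area method is classical \cite{St}. The reduction follows the pattern of \cite{DKM,EGP}, where the number of bubbles is fixed.

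Section \ref{sec2} studies limits of solutions, Section \ref{sec3} contains the min-max argument, and Section \ref{sec4} constructs the solutions and completes the proofs. We pass to subsequences without changing notation. The letters $C$ and $c$ denote positive constants whose values may change.

\section{Limits of solutions with large mass}\label{sec2}

In Section \ref{2.1} we estimate the symmetrized Green kernel. In Section \ref{2.2} we show that limits of solutions are critical potentials. Section \ref{2.3} describes these potentials, and Section \ref{2.4} compares their energies.

The surface $\overline\Sigma$ lies in a slightly larger open Riemann surface, which admits a holomorphic immersion $z$ into $\mathbb C$ by Gunning-Narasimhan \cite{GN}. We replace $g$ by $|dz|^2$ and absorb the conformal factor in $h$. Then $\Delta_g=-\Delta$, vector fields are $\R^2$-valued functions, and $x-x'$ is defined for nearby points. Let $G$ be the Dirichlet Green function, and $G\nu$ be the potential of a measure $\nu$. Near the diagonal we write
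$$G(x,x')=-\frac1{2\pi}\log|x-x'|+H(x,x'),\qquad\gamma(x)=H(x,x).$$

\subsection{Estimates for the Green function}\label{2.1}

For a vector field $X$ put $K_X(x,x')=X(x)\cdot\nabla_xG+X(x')\cdot\nabla_{x'}G$ if $x\ne x'$, and $K_X(x,x)=0$. If $X$ is supported in a fixed compact subset of $\Sigma$, then
\begin{equation}\label{KX}
K_X(x,x')=-\frac{(X(x)-X(x'))\cdot(x-x')}{2\pi|x-x'|^2}+O(|X(x)|+|X(x')|),
\end{equation}
where the first term is present only when $\dist(x,x')$ is less than a fixed small number. In particular $K_X$ is bounded if $X$ is also Lipschitz.

\begin{lemma}\label{kernel}
$(i)$ Let $x_0$ range over a compact subset of $\Sigma$ and let $\sigma>0$ be small. There is a Lipschitz field $X$ with compact support in $\Sigma$ such that $|X|\le1$, $|{\rm div}X|\le C/\sigma$, $K_X\le C$ everywhere, and $K_X\le C-(2\pi\sigma)^{-1}$ for distinct points of $\overline B_\sigma(x_0)$.\\
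$(ii)$ For each component of $\p\Sigma$ there are a neighborhood $\mathcal V$ and a Lipschitz field $X$, nowhere pointing outward on $\p\Sigma$, such that $\iint K_Xd\nu d\nu\ge c\,\nu(\mathcal V)^2$ for all nonnegative measures $\nu$ with bounded density.
\end{lemma}

\begin{proof}
$(i)$ Take $X=\chi(x)(x-x_0)/\max\{|x-x_0|,\sigma\}$, where $\chi$ is a cut-off function equal to $1$ on a disc $B_{2\sigma_1}(x_0)$ of fixed size. On this disc $X$ is a monotone map, so the first term of \eqref{KX} is nonpositive. It equals $-(2\pi\sigma)^{-1}$ on $\overline B_\sigma(x_0)$. Outside $B_{\sigma_1}(x_0)$ the field is Lipschitz uniformly in $\sigma$, which takes care of the remaining pairs.

$(ii)$ Choose conformal coordinates $(\vartheta,t)\in(\R/2\pi\mathbb Z)\times[0,t_0)$ on a collar of the component. Extend $t$ to a smooth defining function of $\p\Sigma$, positive in $\Sigma$. Put $\mathcal P(a)=\sinh a/(\cosh a-\cos(\vartheta-\vartheta'))$. The Green function of the half cylinder,
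$$G_0=\frac1{4\pi}\log\frac{\cosh(t+t')-\cos(\vartheta-\vartheta')}{\cosh(t-t')-\cos(\vartheta-\vartheta')},$$
satisfies $4\pi\p_tG_0=\mathcal P(t+t')+\mathcal P(t'-t)$ and $2\pi(\p_t+\p_{t'})G_0=\mathcal P(t+t')$. By reflection, $G-G_0$ is $tt'$ times a smooth function. Hence, if $t\le t'$ and $|\vartheta-\vartheta'|+t+t'$ is small,
\begin{equation}\label{bdry}
\p_tG\ge0,\qquad(\p_t+\p_{t'})G\ge c\,\mathcal P(t+t').
\end{equation}
Away from the diagonal, Hopf's lemma shows that $G$ is $tt'$ times a positive smooth function. So there is $\delta_0>0$ with the following properties. The first inequality in \eqref{bdry} holds whenever $x$ is in the collar with $t\le2\delta_0$, and $x'$ is either outside the collar or has $t'\ge t$. The second holds whenever both points are in the collar with $t,t'\le2\delta_0$.

Let $X=\varphi(t)\p_t$ on the collar, with $\varphi=(2\delta_0-t)_+$, and $X=0$ elsewhere. For points of the collar with $t\le t'$,
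$$K_X=\varphi(t')(\p_t+\p_{t'})G+(\varphi(t)-\varphi(t'))\p_tG.$$
Thus $K_X\ge0$ everywhere, and $K_X\ge c\,\mathcal P(t+t')$ off the diagonal of $\mathcal V\times\mathcal V$, where $\mathcal V$ is the part $\{t<\delta_0\}$ of the collar. Finally $\mathcal P(t+t')=\sum_{l\in\mathbb Z}e^{-|l|(t+t')}e^{il(\vartheta-\vartheta')}$. Each term has a nonnegative integral over $\mathcal V\times\mathcal V$, and the term $l=0$ gives $\nu(\mathcal V)^2$.
\end{proof}

\subsection{Compactness analysis}\label{2.2}

\begin{lemma}\label{hopf}
Let probability measures $\nu_n$ converge weakly to a measure $\mu$ with compact support in $\Sigma$ and $\mu(B_\sigma)\le C\sqrt\sigma$ for all discs. If $\iint K_Xd\nu_nd\nu_n\to0$ for every smooth field $X$ with compact support in $\Sigma$, then $G\mu$ is a critical potential.
\end{lemma}

\begin{proof}
The kernel $K_X$ is bounded and continuous off the diagonal, and $\mu$ has no atoms. Hence $\iint K_Xd\mu d\mu=0$. Let $\mu_\eps$ be mollifications of $\mu$ and $U_\eps=G\mu_\eps$. The bound on discs gives $\iint Gd\mu_\eps d\mu_\eps\to\iint Gd\mu d\mu<\infty$, so $U_\eps\to U=G\mu$ in $W_0^{1,2}(\Sigma)$. We let $\eps\to0$ in
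$$\frac12\iint K_Xd\mu_\eps d\mu_\eps=\int_\Sigma\Big(\nabla U_\eps\otimes\nabla U_\eps-\frac12|\nabla U_\eps|^2{\rm Id}\Big):\nabla X\,dx.$$
It follows that $\nabla U\otimes\nabla U-\frac12|\nabla U|^2{\rm Id}$ is divergence free. This says that $\p_{\bar z}(\p_zU)^2=0$, and Weyl's lemma applies.
\end{proof}

\begin{proposition}\label{compact}
Let $u_n$ solve \eqref{GE} with parameters $\lambda_n>0$ and masses $\rho_n\to\infty$. Up to a subsequence, $u_n/\rho_n\to U$ in $W_0^{1,q}(\Sigma)$ for all $q<2$, where $U$ is a critical potential with $m(U)=1$. Moreover $\liminf L_n/\rho_n\ge\max U$.
\end{proposition}

\begin{proof}
Put $\nu_n=\rho_n^{-1}\lambda_nhe^{u_n}dx$, so that $u_n=\rho_nG\nu_n$. We may assume $\nu_n\to\mu$ weakly on $\overline\Sigma$. Let $\mathbf v$ be the outward normal. For a Lipschitz field $X$, symmetrization and integration by parts give
$$\frac{\rho_n}2\iint K_Xd\nu_nd\nu_n=\int_\Sigma X\cdot\nabla u_n\,d\nu_n=-\int_\Sigma({\rm div}X+X\cdot\nabla\log h)\,d\nu_n+\frac{\lambda_n}{\rho_n}\int_{\p\Sigma}hX\cdot\mathbf v\,ds.$$
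With the fields of Lemma \ref{kernel} $(ii)$ we get $\nu_n(\mathcal V)^2\le C/\rho_n$, so $\mu$ has compact support in $\Sigma$. With those of Lemma \ref{kernel} $(i)$ we get $\nu_n(B_\sigma)^2\le C\sigma+C/\rho_n$, so $\mu(B_\sigma)\le C\sqrt\sigma$. With a smooth compactly supported field we get $\iint K_Xd\nu_nd\nu_n\to0$. By Lemma \ref{hopf}, $U=G\mu$ is a critical potential. It is continuous, and $G\nu_n\to U$ in $W_0^{1,q}(\Sigma)$.

For any disc $B\subset\Sigma$, Jensen's inequality gives $\rho_n\ge c_B\lambda_n\exp(|B|^{-1}\int_Bu_n)$. Hence $\liminf L_n/\rho_n\ge|B|^{-1}\int_BU$, and we shrink $B$ to a maximum point.
\end{proof}

\subsection{The structure of critical potentials}\label{2.3}

In this subsection and the next, lengths refer to the flat cone metric $|Q_U|=|\nabla U|^2|dz|^2$.

\begin{lemma}\label{structure}
Let $U\ne0$ be a critical potential.\\
$(i)$ There are finitely many components $\Gamma_i$ of level sets $\{U=\alpha_i\}$, each a circle or a finite graph with all valences at least three, such that $\Sigma\setminus\bigcup\Gamma_i$ is a finite union of flat cylinders $C_c=(\R/\ell_c\mathbb Z)\times(\alpha_c^-,\alpha_c^+)$. On $C_c$, the function $U$ is the second coordinate.\\
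$(ii)$ The measure $\mu_U$ is twice the arc length on the \emph{ridge}, which is the union of those edges of the $\Gamma_i$ that have $U<\alpha_i$ on both sides.\\
$(iii)$ $U$ is the distance to $\p\Sigma$.\\
$(iv)$ After removing finitely many points, the ridge is a finite union of open arcs $e$. Each $e\subset\Gamma_i$ is the middle line $\{t=0\}$ of an embedded flat rectangle $(0,l_e)\times[-\alpha_i,\alpha_i]$ on which $U=\alpha_i-|t|$. These rectangles are disjoint.
\end{lemma}

\begin{proof}
Near $\p\Sigma$ the function $U$ is harmonic and extends by odd reflection. So $Q_U$ is holomorphic on the double of $\Sigma$. It has finitely many zeros, and none on $\p\Sigma$ by Hopf's lemma. In particular $U$ is Lipschitz.

Near a point where $Q_U\ne0$, choose a coordinate $w=s+it$ with $Q_U=-dw^2$. Then $U_s=0$ and $U_t=\pm1$ almost everywhere. Since $U$ is superharmonic, it is a concave function of $t$. Thus locally either $U={\rm const}\pm t$, or $U={\rm const}-|t-t_0|$. In the second case $\mu_U=2ds$ on $\{t=t_0\}$.

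Near a zero $x_0$ of order $l$, there are $l+2$ rays on which $dw^2>0$. They bound sectors which $w$ maps onto half discs. The same argument applies in each sector. After shrinking the neighborhood, $U=U(x_0)\pm|t|$ in each sector, and concavity forbids the sign $+$ in two adjacent sectors.

Therefore every positive level set is a finite graph without free ends. By compactness, only finitely many components of level sets contain a zero or a point of ${\rm supp}\,\mu_U$. These are the $\Gamma_i$. On their complement, $U$ is harmonic without critical points and all its level curves are closed. This gives $(i)$ and $(ii)$.

From any point, including a zero, one can move along a vertical line so that $U$ decreases at unit speed. This can be continued until $\p\Sigma$ is reached. Since $U$ is $1$-Lipschitz, $(iii)$ follows. A descending line cannot arrive at a ridge point that is not a zero, because $U$ has a strict maximum there in the vertical direction. So two descending lines that start on the ridge and avoid the zeros are either equal or disjoint after their initial points. Only finitely many of these lines run into a zero, since each zero has finitely many vertical rays. Remove their initial points, the zeros, and one point from each circle of the ridge. The remaining lines sweep out the rectangles in $(iv)$.
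\end{proof}

There is no such $U$ on the disc, because the sphere has no nonzero holomorphic quadratic differential. Thus Proposition \ref{compact} contains the mass bound of \cite{Ba} for smooth $h$.

We say that $C_c$ is \emph{below} $\Gamma_i$ if its upper end lies on $\Gamma_i$, and \emph{above} $\Gamma_i$ if its lower end does. With $m_i=\mu_U(\Gamma_i)$, we have
\begin{equation}\label{flux}
\sum_{c\ {\rm below}\ \Gamma_i}\ell_c-\sum_{c\ {\rm above}\ \Gamma_i}\ell_c=m_i,\qquad D(U)=\sum_i\alpha_im_i=\sum_c(\alpha_c^+-\alpha_c^-)\ell_c.
\end{equation}

\subsection{A length-area inequality}\label{2.4}

\begin{lemma}\label{lengtharea}
Let $U,U'$ be nonzero critical potentials, and let $\Gamma_i,C_c,m_i$ belong to $U$. Assume that for each $c$ there is a closed level curve of $U'$ which contains no zero of $Q_{U'}$ and is homotopic to the core of $C_c$. Let $\ell_c'$ be its length in the metric $|Q_{U'}|$. If
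\begin{equation}\label{balance}
\sum_{c\ {\rm below}\ \Gamma_i}\ell_c'-\sum_{c\ {\rm above}\ \Gamma_i}\ell_c'=m_i\quad{\rm for\ all}\ i,
\end{equation}
then $D(U')\ge D(U)$, with equality only if $U'=U$.
\end{lemma}

\begin{proof}
A closed trajectory of a holomorphic quadratic differential minimizes length in its free homotopy class \cite[Section 17]{St}. So in the coordinates $(s,t)$ of $C_c$ we have $\int_0^{\ell_c}|\nabla U'|ds\ge\ell_c'$ for almost every $t$. Put $b_c=\alpha_c^+-\alpha_c^-$. By \eqref{balance} and \eqref{flux}, $\sum b_c\ell_c'=\sum\alpha_im_i=\sum b_c\ell_c=D(U)$. The Cauchy-Schwarz inequality gives
$$D(U')\ge\sum_cb_c\frac{(\ell_c')^2}{\ell_c}=D(U)+\sum_cb_c\frac{(\ell_c'-\ell_c)^2}{\ell_c}.$$
In case of equality, $\ell_c'=\ell_c$ and $|\nabla U'|=|\nabla U|$ on every $C_c$. Then the two metrics agree, and $U'=U$ by Lemma \ref{structure} $(iii)$.
\end{proof}

Apply the lemma with $U=\kappa^{-1}m(U')U_*$, using level curves of $U'$ close to $\p\Sigma$. Their lengths are the fluxes of $U'$ through the boundary components, so they add up to $m(U')$. We obtain, for every critical potential $U'$,
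\begin{equation}\label{sharp}
m(U')^2\le\kappa D(U'),\quad\mbox{with equality only for multiples of }U_*.
\end{equation}

\section{Critical points of the vortex energy}\label{sec3}

In this section we fix a critical potential $U$ with $m(U)=1$ and find critical configurations of many vortices distributed like $\mu=\mu_U$. Section \ref{3.1} contains estimates that are uniform in the number of vortices, and Section \ref{3.2} controls vortices far from the ridge. We construct linking sets in Section \ref{3.3} and complete the min-max argument in Section \ref{3.4}.

Let $I=\{i:m_i>0\}$, and fix $\delta>0$ with $4\delta<\alpha_c^+-\alpha_c^-$ for all $c$. For $i\in I$, let $N_i$ be the component of $\{|U-\alpha_i|\le\delta\}$ containing $\Gamma_i$, and put $\tau=|U-\alpha_i|$ on $N_i$. The $N_i$ are disjoint compact surfaces in $\Sigma$, and $N_i$ retracts by deformation onto $\Gamma_i$. Its boundary consists of \emph{lower walls}, where $U=\alpha_i-\delta$, and \emph{upper walls}, where $U=\alpha_i+\delta$. Put $N=\bigcup_{i\in I}N_i$.

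Given positive integers $k_i$, $i\in I$, with sum $k$, divide $\{1,\dots,k\}$ into groups of sizes $k_i$. Let $\X$ be the set of configurations $\xi=(\xi_1,\dots,\xi_k)$ of distinct points such that the $i$-th group lies in $N_i$. The vortex energy is
$$\Phi(\xi)=\sum_{j=1}^k\Big(\gamma(\xi_j)+\frac1{4\pi}\log h(\xi_j)+S_j\Big),\qquad S_j=\sum_{l\ne j}G(\xi_j,\xi_l).$$
We write $\nu_\xi=k^{-1}\sum\delta_{\xi_j}$, and $|v|_1=\sum|v_j|$ for $v\in(\R^2)^k$. Choose smooth functions $f_l$ with $\|f_l\|_{C^1}\le1$ whose span is dense in $C(\overline\Sigma)$, and put
$$\dd(\xi)=\Big(\sum_{l\ge1}4^{-l}\Big(\int f_l\,d(\nu_\xi-\mu)\Big)^2\Big)^{1/2}.$$
Then $\dd(\xi)\to0$ means that $\nu_\xi\to\mu$ weakly. Along a motion with velocity $v$, the function $\dd$ changes at a rate at most $|v|_1/k$. A sequence of data $(k_i)$ is called \emph{admissible} if $k\to\infty$ and $k_i/k\to m_i$.

\begin{proposition}\label{minmax}
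For every $r>0$ there is $\eta>0$ with the following property. Suppose that $k>1/\eta$ and $|k_i/k-m_i|<\eta$ for all $i\in I$. If $F\in C^1(\X)$ satisfies $|F-\Phi|\le1$ and $|\nabla F-\nabla\Phi|_1\le1$, then there is $\xi\in\X$ with $\nabla F(\xi)=0$ and $\dd(\xi)\le r$.
\end{proposition}

\subsection{Uniform estimates with respect to $k$}\label{3.1}

For a vector field $X$ with $|X|\le1$ and $\xi\in\X$,
\begin{equation}\label{virial}
\sum_jX(\xi_j)\cdot\nabla_j\Phi=\sum_{j\ne l}K_X(\xi_j,\xi_l)+O(k).
\end{equation}
By Lemma \ref{kernel} $(i)$, the number $n$ of points of $\xi$ in any disc of radius $\sigma$ therefore satisfies
\begin{equation}\label{count}
n(n-1)\le C\sigma(k^2+|\nabla\Phi(\xi)|_1).
\end{equation}
In particular, if $|\nabla\Phi(\xi)|_1\le k^2$, then the points are $ck^{-2}$ apart and
\begin{equation}\label{morrey}
\sharp\{l\ne j:\dist(\xi_l,\xi_j)\le\sigma\}\le Ck\sqrt\sigma\quad\mbox{for all $j$ and }\sigma>0.
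\end{equation}

\begin{lemma}\label{limit}
Let $k\to\infty$, $\xi\in\X$ and $\nu_\xi\to\nu$.\\
$(i)$ $\iint Gd\nu d\nu\le\liminf\Phi(\xi)/k^2$.\\
$(ii)$ If \eqref{morrey} holds, then $\max_j|S_j/k-G\nu(\xi_j)|\to0$ and $\Phi(\xi)/k^2\to D(G\nu)$.\\
$(iii)$ If $|\nabla\Phi(\xi)|_1=o(k^2)$, then $G\nu$ is a critical potential.
\end{lemma}

\begin{proof}
The kernel $\min\{G,M\}$ is continuous on $N\times N$, and $(i)$ follows by letting $k\to\infty$ and then $M\to\infty$. Under \eqref{morrey}, we have $k^{-1}\sum_{l\ne j}(G(\xi_j,\xi_l)-M)_+\le Ce^{-\pi M}$, and $\nu$ obeys the same bound. This gives $(ii)$. Part $(iii)$ follows from \eqref{virial}, \eqref{count} and Lemma \ref{hopf}.
\end{proof}

\begin{lemma}\label{isolated}
There is $r_0>0$ such that the following holds along any admissible sequence. If $\xi\in\X$, $\dd(\xi)\le r_0$, $|\nabla\Phi(\xi)|_1=o(k^2)$ and $\limsup\Phi(\xi)/k^2\le D(U)$, then $\dd(\xi)\to0$.
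\end{lemma}

\begin{proof}
Let $\nu$ be a limit of $\nu_\xi$. By Lemma \ref{limit}, $U'=G\nu$ is a critical potential with $D(U')\le D(U)$. The measure $\nu$ is carried by $N$, and $\nu(N_i)=m_i$. The middle curves of the cylinders $C_c$ lie outside $N$. If $r_0$ is small, $U'$ is therefore $C^1$ close to $U$ near these curves, and has a regular closed level curve close to each of them. The length $\ell_c'$ of this level curve is the upward flux of $\nabla U'$ through the middle curve.

The middle curves bound disjoint regions $\Omega_i\supset\Gamma_i$, and $\nu(\Omega_i)=m_i$ for all $i$, including $i\notin I$. So the divergence theorem gives \eqref{balance}. By Lemma \ref{lengtharea}, $U'=U$.
\end{proof}

\subsection{Descent near the walls}\label{3.2}

Closeness of $\nu_\xi$ to $\mu$ does not exclude a small proportion of points far from the ridge. The next lemma shows that some of these points can always be moved down the gradient of $U$ with a definite gain.

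\begin{lemma}\label{walls}
There are $r_1,c>0$ such that the following holds for large $k$. Let $\xi\in\X$, $\dd(\xi)\le r_1$ and $\max_j\tau(\xi_j)\ge\delta/2$. Then there are numbers $\varphi_j\in[0,1]$, not all zero and vanishing when $\tau(\xi_j)\le\delta/4$, such that $v_j=-\varphi_j\nabla U(\xi_j)$ satisfies $d\Phi(\xi)v\le-ck|v|_1$.
\end{lemma}

\begin{proof}
Put $\tau_j=\tau(\xi_j)$, $J=\{j:\tau_j\ge\delta/8\}$ and $n(t)=\sharp\{j\in J:\tau_j\ge t\}$. Let $\omega>0$ be a small constant, to be fixed below. Since $\mu$ is carried by $\{\tau=0\}$, we have $\sharp J\le\omega k(\delta/8)^2$ if $r_1$ is small. Let
$$t_*=\max_{j\in J}\Big(\tau_j+\sqrt{n(\tau_j)/(\omega k)}\Big).$$
Suppose the maximum is attained at $j_0$, and put $s=t_*-\tau_{j_0}$. Then $0<s\le\delta/8$, $\delta/2\le t_*\le9\delta/8$, and
\begin{equation}\label{touch}
n(t_*-s)=\omega ks^2,\qquad n(t_*-\sigma)\le\omega k\sigma^2\quad\mbox{for all }\sigma\ge0.
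\end{equation}
Define $\varphi_j=\min\{1,(\tau_j-t_*+2s)_+/s\}$ and $\Lambda=\sum\varphi_j$. Then $\varphi_j=0$ if $\tau_j\le\delta/4$. By \eqref{touch}, $\Lambda\ge\omega ks^2$, and at most $4\Lambda$ of the $\varphi_j$ are nonzero.

If $\varphi_j>0$ and $l\in J$, then
$$|\varphi_j-\varphi_l|\le\frac{4|\tau_j-\tau_l|}{t_*-\tau_l}.$$
Indeed, this follows from the Lipschitz bound $1/s$ if $t_*-\tau_l\le4s$, and from $\tau_j-\tau_l\ge(t_*-\tau_l)/2$ otherwise. Moreover \eqref{touch} gives
$$\sum_{l\in J}\frac1{t_*-\tau_l}=\frac{\sharp J}{2\delta}+\int_0^{2\delta}\frac{n(t_*-\sigma)}{\sigma^2}d\sigma\le C\omega k.$$
The function $\tau$ is Lipschitz on $N$. On $\{\tau\ge\delta/8\}$, the field $\nabla U$ is smooth and does not vanish. By \eqref{KX}, the pairs of indices in $J$ thus contribute at most $C\omega k\Lambda$ to $d\Phi(\xi)v$. The terms involving $\gamma$ and $h$ contribute $O(\Lambda)$.

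As $r_1\to0$, the sum $k^{-1}\sum_{l\notin J}\nabla_xG(x,\xi_l)$ tends to $\nabla U(x)$ uniformly on $\{\tau\ge\delta/4\}$. So the remaining pairs contribute
$$-2k\sum_j\varphi_j\big(|\nabla U(\xi_j)|^2+o(1)\big)\le-c_0k\Lambda,$$
where $c_0>0$ is independent of $\omega$. Since $|v|_1\le C\Lambda$, it remains to fix $\omega$ small, and then $r_1$ small.
\end{proof}

\subsection{Min-max values}\label{3.3}

Consider an admissible sequence. For the arcs $e$ of Lemma \ref{structure} $(iv)$, choose integers $k_e$ with $\sum_{e\subset\Gamma_i}k_e=k_i$ and $k_e/k\to2l_e$. Divide $e$ into $k_e$ equal intervals, and denote all the midpoints by $s_1,\dots,s_k$, numbered according to the groups. In the coordinates of the rectangles define
$$\Theta:[-\delta,\delta]^k\to\X,\qquad\Theta(t_1,\dots,t_k)=\big((s_1,t_1),\dots,(s_k,t_k)\big).$$
When $t_j=\pm\delta$, the $j$-th point is on a lower wall. Let $\mathscr Y=\{\xi\in\X:\tau(\xi_j)=0\mbox{ for all }j\}$.

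\begin{lemma}\label{link}
$(i)$ For configurations $\xi$ in the image of $\Theta$, we have $\limsup\Phi(\xi)/k^2\le D(U)$. If $\Phi(\xi)/k^2\to D(U)$, then $\dd(\xi)\to0$.\\
$(ii)$ For $\xi\in\mathscr Y$, we have $\liminf\Phi(\xi)/k^2\ge D(U)$.\\
$(iii)$ Every map homotopic to $\Theta$ in $\X$, relative to the boundary of the cube, takes a value in $\mathscr Y$.
\end{lemma}

\begin{proof}
$(i)$ In the metric $|Q_U|$, each point of $\xi$ lies on the center line of its own strip, of width comparable to $1/k$. These strips are disjoint, so the points are $c/k$ apart. If $c/k\le\sigma\le\delta$, a ball of radius $\sigma$ contains at most $Ck\sigma$ of the points. Indeed, each of them accounts for an area $c\sigma/k$ in the concentric ball of radius $C\sigma$, whose area is at most $C\sigma^2$. Since $|Q_U|\le C|dz|^2$, condition \eqref{morrey} holds. So if $\nu_\xi\to\nu$, then $\Phi(\xi)/k^2\to D(G\nu)$.

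Let $f\in C_c^\infty(\Sigma)$. On a rectangle with $|t|\le\alpha$, $f$ vanishes at $t=\pm\alpha$, and hence
$$a(s):=\max_{|t|\le\delta}\frac{2\alpha f(s,t)^2}{\alpha^2-t^2}\le\int_{-\alpha}^\alpha f_t(s,t)^2dt.$$
The function $a$ is bounded and continuous. Writing $\alpha$ for the function equal to $\alpha_i$ on $N_i$, we get
$$\Big(\frac1k\sum_jf(\xi_j)\Big)^2\le\frac1k\sum_j\frac{a(s_j)}2\cdot\frac1k\sum_j\Big(\alpha(\xi_j)-\frac{t_j^2}{\alpha(\xi_j)}\Big).$$
The first factor tends to $\sum_e\int_ea\,ds$, which is at most $D(f)$ because the rectangles are disjoint and conformally embedded. By \eqref{flux}, the second tends to $D(U)-\int\tau^2\alpha^{-1}d\nu$. Since $D(G\nu)=\sup_f(\int fd\nu)^2/D(f)$, we obtain
$$D(G\nu)\le D(U)-\int\frac{\tau^2}\alpha d\nu.$$
If $D(G\nu)=D(U)$, then $k^{-1}\sum t_j^2\to0$. So $\nu$ is also the limit of the empirical measures of the points $(s_j,0)$, which is $\mu$.

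$(ii)$ A limit $\nu$ is carried by $\bigcup\Gamma_i$ and has $\nu(\Gamma_i)=m_i$. Thus $\int Ud\nu=D(U)$. The Green kernel is positive definite, so $\iint Gd\nu d\nu\ge2\int Ud\nu-D(U)=D(U)$. Now use Lemma \ref{limit} $(i)$.

$(iii)$ Let $j$ be in the $i$-th group, and lift the segment $\{s_j\}\times[-\delta,\delta]$ to the universal cover $\widetilde N_i$. The preimage of $\Gamma_i$ is a tree without free ends. So the edge crossed by the lifted segment lies on a properly embedded line in this tree. The line separates $\widetilde N_i$, and the segment crosses it exactly once. Define $g_j=-\tau$ on the side containing the end $t=-\delta$, and $g_j=\tau$ on the other side. This function is continuous.

Lift the $j$-th component of the homotopy to $\widetilde N_i$ and compose its final map with $g_j$. We obtain a continuous function on the cube that equals $\pm\delta$ on the faces $t_j=\pm\delta$. By the Poincar\'e-Miranda theorem, these $k$ functions have a common zero. Its image lies in $\mathscr Y$.
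\end{proof}

\subsection{Proof of Proposition \ref{minmax}}\label{3.4}

We may assume $r<\min\{r_0,r_1\}$. If the proposition fails, there are an admissible sequence and functions $F$ with no critical point in $\{\dd\le r\}$. Put $\beta=\max F\circ\Theta$, so that $\beta\le(D(U)+o(1))k^2$ by Lemma \ref{link}. The set
$$Z=\{\xi\in\X:\dd(\xi)\le r,\ F(\xi)\le\beta\}$$
is compact, because $G$ is positive and infinite on the diagonal. By Lemma \ref{isolated}, for large $k$ we have $|\nabla\Phi|_1\ge ck^2$, and hence $\max_j|\nabla_jF|\ge ck/2$, on $Z\cap\{\dd\ge r/2\}$.

We claim that there are $c_1>0$, independent of $k$, and a smooth field $v$ near $Z$ such that
\begin{itemize}
\item[(a)] $dF(v)<0$ on $Z$;
\item[(b)] $dF(v)\le-c_1k|v|_1$ on $Z\cap\{\dd\ge r/2\}$;
\item[(c)] $v_j\cdot\nabla U(\xi_j)\le0$ whenever $\tau(\xi_j)\ge3\delta/4$.
\end{itemize}
Here $\tau$ is extended slightly beyond the walls. Near a point of $Z$ with $\max\tau(\xi_j)\ge\delta/2$, use the field $v_j=-\varphi_j\nabla U(\xi_j)$, with the constants $\varphi_j$ of Lemma \ref{walls}. Near any other point, use the constant field that moves only a point with the largest $|\nabla_jF|$, in the direction $-\nabla_jF$. For small $c_1$, these fields satisfy (a)--(c) in small neighborhoods. The three conditions are convex, so a partition of unity proves the claim. By compactness, $dF(v)\le-\eta_k$ on $Z$ for some $\eta_k>0$.

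Choose a Lipschitz function $0\le\chi\le1$ that vanishes if $\dd\ge r$ or if some point is on a lower wall. We require $\chi=1$ if $\dd\le3r/4$ and every point lying below its graph $\Gamma_i$ has $\tau\le7\delta/8$. The flow of $\chi v$ is defined for all positive times on $\X\cap\{F\le\beta\}$. Indeed $F$ does not increase, no point crosses an upper wall by (c), and no point crosses a lower wall because $\chi$ vanishes there. The flow fixes the image under $\Theta$ of the boundary of the cube.

Take $T=k^2/\eta_k$. By Lemma \ref{link} $(iii)$, some trajectory $\xi(t)$ starts in the image of $\Theta$ and has $\xi(T)\in\mathscr Y$. By Lemma \ref{link} $(i)$ and $(ii)$,
\begin{equation}\label{drop}
F(\xi(0))-F(\xi(T))=o(k^2),\qquad\dd(\xi(0))\to0.
\end{equation}
To pass from $\dd=r/2$ to $\dd=3r/4$ takes a path of $|\cdot|_1$-length at least $kr/4$. By (b), this would lower $F$ by $c_1k^2r/4$. Hence $\dd(\xi(t))\le3r/4$ on $[0,T]$. Also no point ever has $\tau>3\delta/4$ below its graph. Otherwise, by (c), its $\tau$ could never decrease again, whereas it vanishes at time $T$.

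Consequently $\chi=1$ along the trajectory, and $F$ drops by at least $\eta_kT=k^2$. This contradicts \eqref{drop}. $\hfill\Box$

\section{Existence of solutions}\label{sec4}

We now pass from configurations to solutions of \eqref{GE}. Section \ref{4.1} defines approximate solutions, Section \ref{4.2} treats the linearized problem, and Section \ref{4.3} performs the reduction. The theorems are proved in Section \ref{4.4}.

\subsection{Approximate solutions}\label{4.1}

Fix $\theta\in(0,1)$ and an open set $\Sigma'$ with compact closure in $\Sigma$. Put $\eps=\lambda^\theta$, and let $1\le k\le L^2$. For $\xi\in(\Sigma')^k$ define, near $\xi_j$,
$$\psi_j=8\pi H(\cdot,\xi_j)+8\pi\sum_{l\ne j}G(\cdot,\xi_l),\qquad8\eps_j^2=\lambda h(\xi_j)e^{\psi_j(\xi_j)}.$$
Let $\mathscr O$ be the open set of configurations with $\dist(\xi_j,\xi_l)>L^{-5}$ for $j\ne l$ and $\eps_j<\eps$ for all $j$. Since $G>0$, we have $\eps_j\ge c\sqrt\lambda$, so $|\log\eps_j|\le CL$. In this section $P$ denotes any bound of the form $CL^C$, uniform in $k$ and $\xi\in\mathscr O$. Thus $P\eps^a\to0$ for every $a>0$.

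Put $\varrho=L^{-8}$, $B_j=B_{2\varrho}(\xi_j)$, and $y=x-\xi_j$ in $B_j$. Let $\zeta$ be a smooth cut-off function equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Define
$$\overline V_j=\frac{8\eps_j^2}{(\eps_j^2+|y|^2)^2},\quad V_j=\zeta(|y|/\varrho)\overline V_j,\quad Z_{ja}=\frac{\eps_jy_a}{\eps_j^2+|y|^2}\quad(a=1,2),\quad V=\sum_jV_j,\quad W=GV.$$
Note that $\int\overline V_j|y|dy=C\eps_j$. So for a bounded function $q$ and $a_j=\int V_jq$, up to an error $O(P\eps\|q\|_\infty)$,
\begin{equation}\label{expand}
G(V_jq)(x)=\begin{cases}-\frac1{2\pi}\int\log|x-x'|\,V_jq\,dx'+a_jH(x,\xi_j),&x\in B_j,\\a_jG(x,\xi_j),&x\notin B_j.\end{cases}
\end{equation}
Taking $q=1$, we find
\begin{equation}\label{W}
W=-2\log(\eps_j^2+|y|^2)+\psi_j+O(P\eps)\quad{\rm in}\ B_j.
\end{equation}
Since $|\nabla\psi_j|\le CL^7$ in $B_j$, this gives $\lambda he^W=\overline V_j(1+O(L^7|y|+P\eps))$ there. Outside the discs $W$ is harmonic, so the maximum principle gives $\lambda he^W\le P\eps^2$. Hence $E=\lambda he^W-V$ satisfies $|E|\le P(\eps+|y|)\overline V_j$ in $B_j$ and $|E|\le P\eps^2$ elsewhere. It follows that
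\begin{equation}\label{error}
\|E\|_{L^1}+\|G|E|\|_\infty\le P\eps,\qquad\|W\|_\infty\le P.
\end{equation}

\subsection{The linearized problem}\label{4.2}

\begin{lemma}\label{linear}
For small $\lambda$ and every $f\in C(\overline\Sigma)$, there are unique $\phi\in C(\overline\Sigma)$ and numbers $c_{ja}$ with
$$\phi=f+G\Big(V\phi+\sum_{j,a}c_{ja}V_jZ_{ja}\Big),\qquad\int V_jZ_{ja}\phi\,dx=0\quad\mbox{for all }j,a.$$
Moreover $\|\phi\|_\infty+\max|c_{ja}|\le P\|f\|_\infty$.
\end{lemma}

\begin{proof}
The problem is Fredholm of index zero, so it suffices to prove the estimate. Put $M=\|\phi\|_\infty+\max|c_{ja}|$, $q_j=\phi+\sum_ac_{ja}Z_{ja}$, $a_j=\int V_jq_j$ and $A=\max|a_j|\le CM$. On $\R^2$ define
$$w_j(y)=-\frac1{2\pi}\int\log|y-y'|\,V_jq_j\,dy'+b_j,\qquad b_j=a_j\gamma(\xi_j)+\sum_{l\ne j}a_lG(\xi_j,\xi_l).$$
By \eqref{expand},
\begin{equation}\label{phi}
\phi=f+w_j+O(PA|y|+P\eps M)\ \ {\rm in}\ B_j,\qquad\phi=f+O(PA+P\eps M)\ \ \mbox{outside the discs}.
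\end{equation}
Therefore, on all of $\R^2$,
$$-\Delta w_j=\overline V_j\Big(w_j+\sum_ac_{ja}Z_{ja}+e_j\Big),\qquad|e_j|\le\|f\|_\infty+PM(\eps+|y|^{1/2}).$$
For $|y|\ge\varrho/2$ we have used $|w_j|\le PM|y|^{1/2}$. Thus the norm of $e_j$ in $L^2(\overline V_jdy)$ is at most $C\eta$, where $\eta=\|f\|_\infty+PM\eps^{1/2}$.

Stereographic projection of $y/\eps_j$ carries $\overline V_jdy$ to twice the area element of the unit sphere, and the equation becomes
$$-\Delta_{S^2}w_j-2w_j=2\sum_ac_{ja}Z_{ja}+2e_j-a_j\delta_\infty.$$
The kernel of $\Delta_{S^2}+2$ is spanned by the orthogonal functions $Z_{j1},Z_{j2}$ and $Z_{j0}=(\eps_j^2-|y|^2)/(\eps_j^2+|y|^2)$. Their values at $\infty$ are $0,0,-1$. Testing against them gives $|c_{ja}|+|a_j|\le C\eta$.

The function $\widetilde w_j=w_j+\frac{a_j}{4\pi}\log(1+|y|^2/\eps_j^2)$ solves an equation on $S^2$ with the same operator and a right side that is $O(\eta)$ in $L^2$. Hence, uniformly,
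$$\widetilde w_j=\beta_0Z_{j0}+\beta_1Z_{j1}+\beta_2Z_{j2}+O(\eta).$$
The orthogonality conditions on $\phi$ give $\beta_1,\beta_2=O(\eta)$. By its definition, $\widetilde w_j(\infty)=b_j-\frac{a_j}{2\pi}\log\eps_j=O(P\eta)$, so $\beta_0=O(P\eta)$. Thus $|w_j|\le P\eta$ in $B_j$. Now \eqref{phi} yields $M\le P\|f\|_\infty+PM\eps^{1/2}$, and the last term can be absorbed.
\end{proof}

\subsection{The reduced problem}\label{4.3}

\begin{proposition}\label{reduction}
For small $\lambda$ there is $R\in C^1(\mathscr O)$ with $|R|+|\nabla R|_1\le P\eps$, such that every critical point of $\Phi+R$ gives a solution $u$ of \eqref{GE} with $\|\lambda he^u-V\|_{L^1}\le P\eps$.
\end{proposition}

\begin{proof}
We first look for $u=W+\phi$, vanishing on $\p\Sigma$, with
\begin{equation}\label{projected}
-\Delta u=\lambda he^u+\sum_{j,a}c_{ja}V_jZ_{ja},\qquad\int V_jZ_{ja}\phi\,dx=0.
\end{equation}
This is the problem of Lemma \ref{linear} with $f=G(Ee^\phi+V(e^\phi-1-\phi))$. By \eqref{error}, it is solved by a contraction on $\{\|\phi\|_\infty\le\eps^{1/2}\}$. The solution satisfies $\|\phi\|_\infty+\max|c_{ja}|\le P\eps$, and is $C^1$ in $\xi$ by the implicit function theorem. In particular
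\begin{equation}\label{close}
\|\lambda he^u-V\|_{L^1}+\|\Delta u+V\|_{L^1}\le P\eps.
\end{equation}

Put $\mathcal I(\xi)=\frac12D(u)-\lambda\int he^udx$. By \eqref{close}, $\mathcal I=\frac12\int WVdx-8\pi k+O(P\eps)$. By \eqref{W},
$$\int WV_jdx=8\pi\big(\psi_j(\xi_j)-2\log\eps_j^2-2\big)+O(P\eps).$$
Inserting the definition of $\eps_j$, we obtain a constant $C_{k,\lambda}$ such that
\begin{equation}\label{energy}
\mathcal I=C_{k,\lambda}-32\pi^2\Phi+O(P\eps).
\end{equation}

We turn to derivatives. Write $\p_b$ for $\p/\p x_b$, and $\p_{lb}$ for the derivative in the $b$-th coordinate of $\xi_l$. Since $|\p_{lb}\log\eps_j|\le P$, we have $\p_{lb}V=-\p_bV_l+O(P)V$. So in $B_j$,
$$\p_{lb}W=4\delta_{jl}Z_{jb}/\eps_j+O(P),\qquad\p_bW=-4Z_{jb}/\eps_j+O(P).$$
Both $\p_{lb}(V_jZ_{ja})$ and $\p_b(V_jZ_{ja})$ have $L^1$ norm at most $P/\eps_j$. By differentiating the orthogonality conditions, or by integrating by parts, we see that the integrals of $V_jZ_{ja}$ against $\p_{lb}\phi$ and $\p_b\phi$ are $O(P\eps/\eps_j)$. As $\int\overline V_jZ_{ja}Z_{jb}\,dy=\frac{2\pi}3\delta_{ab}$, we get
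\begin{equation}\label{pairing}
\eps_j\int V_jZ_{ja}\,\p_{lb}u\,dx=\frac{8\pi}3\delta_{jl}\delta_{ab}+O(P\eps),\qquad\eps_j\int V_jZ_{ja}\,\p_bu\,dx=-\frac{8\pi}3\delta_{ab}+O(P\eps).
\end{equation}
Let $T_{ja}=\frac{8\pi}3c_{ja}/\eps_j$. From \eqref{projected} and the first formula in \eqref{pairing},
\begin{equation}\label{gradient}
\p_{lb}\mathcal I=T_{lb}+O(P\eps|T|).
\end{equation}
Hence at a critical point of $\mathcal I$ all $c_{ja}$ vanish, and $u$ solves \eqref{GE}.

To compute $T$, multiply \eqref{projected} by $\p_bu$ and integrate over $B_j$. We have $|\Delta u|\le P\eps^2$ outside the discs $B_\varrho(\xi_l)$. Together with \eqref{close}, this shows that $\nabla u=\nabla(-4\log|y|+\psi_j)+O(P\eps)$ on $\p B_j$. Since $\psi_j$ is harmonic, the left side is
$$\int_{\p B_j}\Big(\frac12|\nabla u|^2\mathbf v_b-\p_{\mathbf v}u\,\p_bu\Big)ds=8\pi\p_b\psi_j(\xi_j)+O(P\eps).$$
After an integration by parts, \eqref{close} and \eqref{pairing} show that the right side is
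$$-8\pi\p_b\log h(\xi_j)-T_{jb}+O(P\eps(1+|T|)).$$
Now $4\pi\nabla_j\Phi=\nabla(\psi_j+\log h)(\xi_j)$ and $|\nabla\Phi|\le P$. Hence $T=-32\pi^2\nabla\Phi+O(P\eps)$. In view of \eqref{energy} and \eqref{gradient}, we may take $R=(C_{k,\lambda}-\mathcal I)/(32\pi^2)-\Phi$.
\end{proof}

\subsection{Completion of the proofs}\label{4.4}

\begin{proposition}\label{realize}
Let $U$ be a critical potential with $m(U)=1$, and let $A>\max U$. Put $\theta=(1-A^{-1}\max U)/4$, and use the notation of Section \ref{sec3}. For every $r>0$ there are $\eta,\lambda_0>0$ with the following property. If $\lambda<\lambda_0$ and
$$1/\eta<k\le L/(8\pi A),\qquad|k_i/k-m_i|<\eta\quad(i\in I),$$
then there are $\xi\in\X$ with $\dd(\xi)\le r$ and a solution $u$ of \eqref{GE} with $\|\lambda he^u-V\|_{L^1}\le\lambda^{\theta/2}$.
\end{proposition}

\begin{proof}
Choose $\Sigma'\supset N$. We may assume that $r$ is small. Consider the configurations $\xi\in\X$ with $|\nabla\Phi(\xi)|_1\le2$ and $\dd(\xi)\le2r$. They satisfy \eqref{morrey}, and their points are $ck^{-2}$ apart. By Lemma \ref{limit} $(ii)$, if $r$ is small and $k$ is large, then $S_j\le k(\max U+A\theta)$. Hence $\eps_j^2\le C\lambda e^{8\pi S_j}\le C\lambda^{3\theta}$, and these configurations belong to $\mathscr O$.

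Let $\chi_0$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put
$$\chi=\chi_0(k|\nabla\Phi|^2)\,\chi_0(\dd^2/r^2),\qquad F=\Phi+\chi R.$$
The support of $\chi$ in $\X$ consists of configurations of the above kind, and $|\nabla\chi|\le P$ there. So $F\in C^1(\X)$ and $|F-\Phi|+|\nabla F-\nabla\Phi|_1\le P\eps$. Proposition \ref{minmax} gives $\xi$ with $\nabla F(\xi)=0$ and $\dd(\xi)\le r$. Then $|\nabla\Phi(\xi)|\le P\eps$, so $\chi(\xi)=1$ and $\nabla\chi(\xi)=0$. Thus $\xi$ is a critical point of $\Phi+R$, and Proposition \ref{reduction} applies.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm1}.}
$(i)$ If $\rho_n$ is bounded, the conclusion holds with $U=0$. Otherwise Proposition \ref{compact} gives $u_n/\rho_n\to U_1$ and $\rho_n/L_n\to a$, where $m(U_1)=1$ and $0\le a\le1/\max U_1$. Take $U=aU_1$.

$(ii)$ For $U=0$, use the small solution given by the implicit function theorem. Suppose $0<\max U<1$, and put $m=m(U)$. Apply Proposition \ref{realize} to $U/m$, with $A=1/m$, with $k=\lfloor mL/8\pi\rfloor$, and with admissible integers $k_i$. We let $r\to0$ slowly enough as $\lambda\to0$. Each $V_j$ is supported in $B_\varrho(\xi_j)$ and has integral $8\pi+O(P\eps^2)$. Hence $L^{-1}\lambda he^{u_\lambda}dx\to\mu_U$ weakly on $\overline\Sigma$, which proves the claim. If $\max U=1$, apply this to $(1-1/n)U$, and let $n\to\infty$ slowly as $\lambda\to0$.

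$(iii)$ Necessity is Proposition \ref{compact}. For sufficiency, apply $(ii)$ to $U/\max U$ and divide $u_\lambda$ by its mass. $\hfill\Box$

\vspace{2ex}

\noindent{\it Proof of Theorem \ref{thm2}.}
Let $U$ be a critical potential with $\max U\le1$. By \eqref{sharp},
$$m(U)^2\le\kappa D(U)=\kappa\int Ud\mu_U\le\kappa\,m(U).$$
So $m(U)\le\kappa$, with equality only for $U=U_*$. Theorem \ref{thm1} $(i)$ now gives $\limsup M(\lambda)/L\le\kappa$, as well as the second assertion. Theorem \ref{thm1} $(ii)$, applied to $U_*$, gives $\liminf M(\lambda)/L\ge\kappa$. $\hfill\Box$

\vspace{2ex}

\noindent{\it Proof of Theorem \ref{thm3}.}
Normalize $m(U)=1$, and fix $A$ and $r$ in Proposition \ref{realize}. The set $I$ has $\mathfrak n(U)$ elements. So at least $cL^{\mathfrak n(U)}$ integer vectors $(k_i)$ satisfy the conditions of that proposition. The solution associated with $(k_i)$ has mass $8\pi k_i+o(1)$ in the fixed region $\Omega_i\supset N_i$ used in the proof of Lemma \ref{isolated}. Hence these solutions are distinct.

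It remains to construct the examples. A surface of genus $\mathfrak g$ with $p$ boundary components consists of $2\mathfrak g-2+p$ pairs of pants, joined to each other and to the boundary by $3\mathfrak g-3+2p$ tubes. Choose a tree of tubes that is rooted at one boundary component and reaches every pair of pants. Each pair of pants then has one incoming tube, and $\mathfrak g-1+p$ tubes lie outside the tree. Give the boundary the level $0$, and give each pair of pants the level equal to its distance from the root in the tree.

Replace each tube outside the tree by two flat cylinders of circumference $1$. They rise from the levels of its two ends to a common circle, at a level above all the pants. Then work from the leaves to the root. If the two other ends of a pair of pants have circumferences $\ell'$ and $\ell''$, replace its incoming tube by a flat cylinder of circumference $\ell'+\ell''+2$ joining the corresponding levels. Replace the pair of pants by two loops of lengths $\ell'$ and $\ell''$ joined by a segment of length $1$. Glue the incoming cylinder from below, along both loops and both sides of the segment. Glue the other two cylinders from above, along the loops.

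The result is a flat surface of the same topological type, with cone angles $3\pi$, and hence a Riemann surface with boundary. Its level function $U$ is a critical potential. The measure $\mu_U$ is carried by $2\mathfrak g-2+p$ segments and $\mathfrak g-1+p$ circles, which lie in distinct components of level sets. Thus $\mathfrak n(U)=3\mathfrak g-3+2p$. When $\mathfrak g=0$, the surface is conformal to a smooth planar domain by Koebe's theorem. $\hfill\Box$

\begin{thebibliography}{99}

\bibitem{BP} S. Baraket, F. Pacard, Construction of singular limits for a semilinear elliptic equation in dimension 2, Calc. Var. Partial Differential Equations 6 (1998) 1--38.

\bibitem{Ba} L. Battaglia, Uniform bounds for solutions to elliptic problems on simply connected planar domains, arXiv:1809.05684.

\bibitem{CLMP} E. Caglioti, P.-L. Lions, C. Marchioro, M. Pulvirenti, A special class of stationary flows for two-dimensional Euler equations: a statistical mechanics description, Comm. Math. Phys. 143 (1992) 501--525.

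\bibitem{CL} C.-C. Chen, C.-S. Lin, Topological degree for a mean field equation on Riemann surfaces, Comm. Pure Appl. Math. 56 (2003) 1667--1727.

\bibitem{De} J.-M. Delort, Existence de nappes de tourbillon en dimension deux, J. Amer. Math. Soc. 4 (1991) 553--586.

\bibitem{DKM} M. del Pino, M. Kowalczyk, M. Musso, Singular limits in Liouville-type equations, Calc. Var. Partial Differential Equations 24 (2005) 47--81.

\bibitem{DJLW} W. Ding, J. Jost, J. Li, G. Wang, Existence results for mean field equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 16 (1999) 653--666.

\bibitem{Dj} Z. Djadli, Existence result for the mean field problem on Riemann surfaces of all genuses, Commun. Contemp. Math. 10 (2008) 205--220.

\bibitem{EGP} P. Esposito, M. Grossi, A. Pistoia, On the existence of blowing-up solutions for a mean field equation, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 22 (2005) 227--257.

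\bibitem{GG} F. Gladiali, M. Grossi, Singular limit of radial solutions in an annulus, Asymptot. Anal. 55 (2007) 73--83.

\bibitem{GN} R. C. Gunning, R. Narasimhan, Immersion of open Riemann surfaces, Math. Ann. 174 (1967) 103--108.

\bibitem{KPRV} M. Kowalczyk, A. Pistoia, P. Rybka, G. Vaira, Free boundary problems arising in the theory of maximal solutions of equations with exponential nonlinearities, arXiv:1808.00125.

\bibitem{KPV} M. Kowalczyk, A. Pistoia, G. Vaira, Maximal solution of the Liouville equation in doubly connected domains, arXiv:1808.00127.

\bibitem{LSY} J. Li, L. Sun, Y. Yang, Boundary value problem for the mean field equation on a compact Riemann surface, arXiv:2201.01544.

\bibitem{MR} A. Mart\'inez-Finkelshtein, E. A. Rakhmanov, Critical measures, quadratic differentials, and weak limits of zeros of Stieltjes polynomials, Comm. Math. Phys. 302 (2011) 53--111.

\bibitem{NS} K. Nagasaki, T. Suzuki, Asymptotic analysis for two-dimensional elliptic eigenvalue problems with exponentially dominated nonlinearities, Asymptotic Anal. 3 (1990) 173--188.

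\bibitem{SaSe} E. Sandier, S. Serfaty, Limiting vorticities for the Ginzburg-Landau equations, Duke Math. J. 117 (2003) 403--446.

\bibitem{SS} T. Senba, T. Suzuki, Chemotactic collapse in a parabolic-elliptic system of mathematical biology, Adv. Differential Equations 6 (2001) 21--50.

\bibitem{So} C. Sourdis, Matched asymptotics for large solutions to the Gelfand-Liouville problem in two-dimensional, doubly connected domains, arXiv:1801.08105.

\bibitem{St} K. Strebel, Quadratic Differentials, Springer-Verlag, Berlin, 1984.

\end{thebibliography}
\end{document}
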